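\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}

\title[Sharp pinching for the obstacle problem]{Sharp curvature pinching and semiconvexity for the obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a pinching estimate for the principal curvatures of the free boundary in the classical obstacle problem: up to a universal constant, the largest one is bounded by an arbitrarily small multiple of the absolute value of the smallest one. We find the optimal rate in every dimension $n\ge3$. The estimate contains the mean curvature bound of Colombo and Franceschini, and it holds as soon as the gradient of the right-hand side is Dini continuous, a condition that we show to be necessary. We also obtain the optimal modulus in Caffarelli's semiconvexity estimate, which is $|\log d|^{-2/(n-3)}$ for $n\ge4$ and $\exp(-c|\log d|^{1/2})$ for $n=3$.
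\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}
\subsection{}
We consider solutions $u\in C^{1,1}_{\rm loc}(B_1)$ of the obstacle problem
\begin{equation}\label{eq:obs}
\Delta u=f\chi_{\{u>0\}},\qquad u\ge0\qquad\text{in }B_1\subset\R^n,
\end{equation}
with $f$ positive, and we write $\Omega:=\{u>0\}$, $\Lambda:=\{u=0\}$, $\Gamma:=\de\Omega\cap B_1$ and $d(x):=\dist(x,\Gamma)$. By Caffarelli's theory \cite{Caf77,Caf98}, the free boundary $\Gamma$ is a hypersurface near its regular points, while $\Lambda$ has density zero at all its other points. The local regularity estimates degenerate near those singular points, and one would like to know which curvature bounds remain true uniformly. We orient $\Gamma$ so that its principal curvatures are nonnegative when $\Omega$ is convex. We denote by $\kappa_{\min}$, $\kappa_{\max}$ and $H$ the smallest one, the largest one and their sum.

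Cusps of $\Lambda$ rule out any bound from below. In the plane, bounds from above under additional assumptions go back to Schaeffer \cite{Sch77} and to Gustafsson and Sakai \cite{GS04}. For $n\ge3$, the anomalous solutions of Figalli and Serra \cite{FS19} show that $\kappa_{\max}$ can be unbounded. Recently, Colombo and Franceschini \cite{CF26} proved that, if $f\in C^{1,\alpha}$, then
\begin{equation}\label{eq:CF}
H\le C\qquad\text{and}\qquad \Delta u-u_{ee}\ge-C\,d\quad\text{for all unit vectors }e,
\end{equation}
with $C$ independent of the solution. These bounds say nothing about a saddle with $\kappa_{\max}=-\kappa_{\min}\gg1$. We show that such saddles do not occur, and we determine how large $\kappa_{\max}$ can be in terms of $\kappa_{\min}$.

Our assumption on the right-hand side is that $f\in C^1(\overline{B_1})$ and
\begin{equation}\label{eq:dini}
f\ge\mu>0,\qquad|\nabla f(x)-\nabla f(y)|\le\omega(|x-y|),\qquad\int_0^1\frac{\omega(t)}{t}\,dt<\infty,
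\end{equation}
where $\omega$ is a concave modulus of continuity. Constants are called \emph{universal} if they depend only on $n$, $\mu$, $\|f\|_{C^1}$ and $\omega$. Under \eqref{eq:dini}, $\Gamma$ is $C^2$ near regular points (Lemma \ref{lem:C2}). For $\eps\in(0,1]$ set
\[
L(\eps):=\begin{cases}\log^2(2/\eps)&\text{if }n=3,\\ \eps^{-(n-3)/2}&\text{if }n\ge4.\end{cases}
\]

\begin{theorem}\label{thm:curv}
Let $u$ solve \eqref{eq:obs}, with $f$ as in \eqref{eq:dini}. If $n\ge3$, then at every regular point of $\Gamma\cap B_{1/2}$
\begin{equation}\label{eq:pinch}
\kappa_{\max}+\eps\,\kappa_{\min}\le e^{CL(\eps)}\qquad\text{for all }\eps\in(0,1],
\end{equation}
with $C$ universal. If $n=2$, the curvature at these points is at most $C$.
\end{theorem}

Optimizing in $\eps$, we find that wherever $\kappa_{\max}$ exceeds a universal constant, $\kappa_{\min}$ is very negative and
\[
\frac{\kappa_{\max}}{|\kappa_{\min}|}\le\begin{cases}C\exp\big(-c\,(\log|\kappa_{\min}|)^{1/2}\big)&\text{if }n=3,\\ C\,(\log|\kappa_{\min}|)^{-2/(n-3)}&\text{if }n\ge4.\end{cases}
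\]
This is an analogue of the Hamilton--Ivey estimate for Ricci flow \cite{Ham95} and of the convexity estimates of Huisken and Sinestrari for mean curvature flow \cite{HS99}.

\begin{remark}[Mean curvature]
Since $H\le(n-2)\kappa_{\max}+\kappa_{\min}$, the choices $\eps=\frac1{2(n-2)}$ and $\eps=1$ show that every principal curvature satisfies
\[
|\kappa_i|\le C-2H .
\]
Thus $H$ is bounded above, as in \eqref{eq:CF}, and it controls the whole second fundamental form.
\end{remark}

\begin{remark}[Viscosity sense]\label{rmk:visc}
Let $z\in\Gamma\cap\de E$, where $E$ is a $C^2$ open set that contains $\Omega$ near $z$. Then $\Lambda$ has positive density at $z$, so $z$ is regular, and the second fundamental form of $\de E$ at $z$ lies below that of $\Gamma$. Hence \eqref{eq:pinch} holds for $\de E$ at $z$. This is the viscosity formulation used in \cite{CF26}.
\end{remark}

Theorem \ref{thm:curv} is the boundary trace of an estimate for the eigenvalues $\lambda_1\le\dots\le\lambda_n$ of $D^2u$.

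\begin{theorem}\label{thm:hess}
Let $u$ solve \eqref{eq:obs}, with $f$ as in \eqref{eq:dini} and $0\in\Gamma$. If $n\ge3$, then
\begin{equation}\label{eq:hess}
\lambda_1(x)+\eps\,\lambda_{n-1}(x)\ge-e^{CL(\eps)}\,d(x)\qquad\text{for all }x\in\Omega\cap B_{1/2},\ \eps\in(0,1],
\end{equation}
with $C$ universal. If $n=2$, then $\lambda_1\ge-Cd$ in $\Omega\cap B_{1/2}$.
\end{theorem}

As $\Delta u-u_{ee}\ge(n-2)\lambda_1+\lambda_{n-1}$, the case $\eps=\frac1{n-2}$ is the second bound in \eqref{eq:CF}. For small $d$ we can instead choose $\eps$ so that $e^{CL(\eps)}=d^{-1/2}$. Since $\lambda_{n-1}\le C$, this gives the following.

\begin{corollary}\label{cor:semi}
Under the assumptions of Theorem \ref{thm:hess}, in $\Omega\cap B_{1/2}$ we have
\[
\lambda_1\ge\begin{cases}-C\exp\big(-c\,|\log d|^{1/2}\big)&\text{if }n=3,\\ -C\,|\log d|^{-2/(n-3)}&\text{if }n\ge4.\end{cases}
\]
\end{corollary}

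For $n\ge3$, the best bound previously available, as recorded in \cite{CF26}, was Caffarelli's $\lambda_1\ge-C|\log d|^{-\alpha(n)}$ with a small exponent $\alpha(n)$ \cite{Caf77}. Logarithmic rates for the convergence of blow-ups at singular points were obtained in \cite{CSV18,FS19}. Our last result shows that the rates above are the true ones, up to the values of $C$ and $c$, which we do not determine.

\begin{theorem}\label{thm:sharp}
In {\rm(a)} and {\rm(b)} let $n\ge3$ and $f\equiv1$; the constants are dimensional.
\begin{enumerate}
\item[(a)] For every small $\eps>0$ there is a solution of \eqref{eq:obs} with a regular point in $\Gamma\cap B_{1/2}$ at which $\kappa_{\max}+\eps\kappa_{\min}\ge e^{cL(\eps)}$.
\item[(b)] There are a solution with $0\in\Gamma$ and points $x_j\to0$ in $\Omega$ at which $\lambda_1\le-\exp(-C|\log d|^{1/2})$ if $n=3$, and $\lambda_1\le-c|\log d|^{-2/(n-3)}$ if $n\ge4$.
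\item[(c)] Let $n\ge2$ and let $\omega$ be any concave modulus with $\int_0^1\omega(t)\,dt/t=\infty$. There are solutions with smooth right-hand sides $f_N\ge\frac12$, bounded in $C^1$ and with $\nabla f_N$ of modulus $\omega$, such that $0$ is a regular point, $\kappa_{\min}(0)\ge0$ and $H(0)\to+\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}[The index $n-1$]
Adding dummy variables to the three-dimensional example in (b) shows that $\lambda_{n-1}$ cannot be replaced by $\lambda_{n-2}$ in \eqref{eq:hess}.
\end{remark}

\subsection{About the proof of Theorem \ref{thm:hess}}
Around a free boundary point we follow two numbers. The first, $M(r)$, measures the failure of convexity in $B_r$. The second, $m(r)$, measures how far an average of $D^2u$ over $B_r$ is from having rank one.

As long as $m\lesssim M$, we prove that $M(r)\lesssim r$. As in \cite{CF26}, which builds on \cite{FS19,SY23}, we linearize to the thin obstacle problem and use the frequency gap of Franceschini and Savin \cite{FrS24}. The delicate homogeneity is $3$, which is treated in \cite{CF26} by truncated frequency formulas and a logarithmic epiperimetric inequality. We need neither. We test the equation against cubic solutions of the thin obstacle problem, a device that Figalli, Ros-Oton and Serra \cite[Lemma 5.3]{FROS20} used at singular points to prove uniqueness of cubic blow-ups. The error due to $f$ is exactly the Dini integral.

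Once $m\gg M$, this remains true at all smaller scales, because $m$ is almost monotone. Averaged Hessians of this kind were used in \cite{ASW13,ALS13}. We then improve the ratio $\eps=M/m$ scale by scale, following the pattern of \cite{Caf77} but with a different mechanism. If $u$ is concave along a direction $e$, the constraint $u\ge0$ forces $\Lambda$ to have at least the capacity of a ribbon along $e$ of width $\sqrt\eps$. That capacity is $\eps^{(n-3)/2}$, or $1/|\log\eps|$ if $n=3$, and it bounds from below the relative gain in $M$. This is the origin of $L(\eps)$.

Finally, either $\lambda_{n-1}\gtrsim m$ away from $\Gamma$, or $\Gamma$ splits into at most two flat graphs and linear theory applies. The splitting argument is adapted from \cite{CF26,SY23}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} contains the known results that we use and the basic properties of $m$. Sections \ref{sec:large} and \ref{sec:small} treat the two regimes above, and Section \ref{sec:proof} completes the proofs of Theorems \ref{thm:curv} and \ref{thm:hess}. The examples are in Appendices \ref{app:rate} and \ref{app:dini}.

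\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Notation and normalization}
The case $n=2$ follows from the case $n=3$ by adding a dummy variable, so we assume $n\ge3$. We write $x=(x',x_n)$, and $D'^2$, $\Delta'$ act on $x'$. We let $\mathcal P_2$ be the set of polynomials $\frac12x\cdot Bx$ with $B\ge0$ and $\tr B=1$. Negative parts are nonnegative. For $\eps\in(0,1]$ we set
\[
\Theta(\eps):=\log(2/\eps)\quad\text{if }n=3,\qquad\Theta(\eps):=\eps^{-(n-3)/2}\quad\text{if }n\ge4 .
\]

We call $u$ \emph{normalized} if $0\in\Gamma$, $f(0)=1$, $|\nabla f|\le\frac12$ and $|D^2u|\le C$ in $B_1$. By the $C^{1,1}$ estimate recalled below, this can be arranged around any point of $\Gamma\cap B_{3/4}$ by a translation, a universal dilation and a division by a constant. For normalized $u$ we set
\[
u_r:=r^{-2}u(r\,\cdot),\qquad f_r:=f(r\,\cdot),\qquad\Lambda_r:=\{u_r=0\},
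\]
so that $\|f_r-1\|_{C^{0,1}(B_1)}\le r$. With the convention $D^2u=0$ on $\Lambda$, we define
\[
M(r):=r+\sup_{\overline{B_r}}\,(\lambda_1)_- .
\]

\subsection{Some known facts}
We use the following results on \eqref{eq:obs} with Lipschitz $f$; see \cite{Caf77,Caf98,Bla01,PSU12}.

\begin{itemize}
\item[(F1)] Solutions with a free boundary point in $B_{3/4}$ satisfy universal interior $C^{1,1}$ bounds. Moreover $\sup_{B_r(x)}u\ge cr^2$ for $x\in\overline\Omega$. If the $u^k$ are normalized and $r_k\to0$, a subsequence of $u^k_{r_k}$ converges locally uniformly to a solution in $\R^n$ with $f\equiv1$, and this limit is convex.
\item[(F2)] The function $(\lambda_1)_-$ is continuous across $\Gamma$. For normalized solutions, $M(r)\le\omega_0(r)$ with a universal modulus $\omega_0$.
\item[(F3)] There is $\beta\in(0,1)$ with the following property. Suppose that solutions $u^k$ in $B_2$, with $f^k\to1$ in $C^{0,1}$, converge uniformly to $\frac12(x_n-b)_+^2$, where $b\in(-\infty,+\infty]$. Then, for large $k$, $\{u^k>0\}\cap B_1=\{x_n>g_k(x')\}\cap B_1$, with $\nabla g_k\to0$ in $C^{0,\beta}$.
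\end{itemize}
We also use the following linear estimates \cite{Wid67,DEK18}.
\begin{itemize}
\item[(F4)] Let $D$ be a bounded $C^{1,\beta}$ domain. If $F$ is Dini continuous, the solution $\Psi\in H_0^1(D)$ of $\Delta\Psi=\divergence F$ is in $C^1(\overline D)$, with an estimate. A harmonic function $W\ge0$ satisfies $W(x)\ge c\dist(x,\de D)W(y)$, where $c$ depends on $D$ and $\dist(y,\de D)$. A bounded harmonic function that vanishes on an open part of $\de D$ is locally Lipschitz up to that part. Finally, nondivergence equations with H\"older coefficients and Dini right-hand side enjoy $C^2$ estimates, with a modulus of continuity for the Hessian, up to a flat boundary with zero data.
\end{itemize}

\subsection{Semiconvexity estimates}
The next lemma is essentially contained in \cite{FS19,CF26}.

\begin{lemma}\label{lem:sub}
Let $u$ solve \eqref{eq:obs} with $\|f-1\|_{C^{0,1}(B_1)}\le\tau\le\frac12$. For every unit vector $e$ there is a continuous subharmonic function $v\ge0$ in $B_1$ with
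\[
v=0\ \text{ on }\Lambda,\qquad(u_{ee})_--C\tau\le v\le(u_{ee})_- .
\]
Moreover, $\lambda_1\ge-C(\|u-p\|_{L^\infty(B_1)}+\tau)$ in $\overline{B_{1/2}}$ for every $p\in\mathcal P_2$.
\end{lemma}

\begin{proof}
Let $\Phi$ solve $\Delta\Phi=f-1$ in $B_1$ with $\Phi=0$ on $\de B_1$, so that $\|\Phi\|_{C^2}\le C_0\tau$. Since $(u-\Phi)_{ee}$ is harmonic in $\Omega$, (F2) shows that $v:=(\Phi_{ee}-u_{ee}-C_0\tau)_+\chi_\Omega$ has the stated properties.

Put $E:=\|u-p\|_{L^\infty(B_1)}+\tau$. As $\Delta(u-p)\le\tau$, testing with a cutoff gives $\|\Delta(u-p)\|_{L^1(B_{7/8})}\le CE$. By the Calder\'on--Zygmund inequality, $D^2(u-p)$ is bounded by $CE$ in weak $L^1(B_{3/4})$. Since $v\le|D^2(u-p)|$, we get $\sup_{B_{1/2}}v\le C\|v\|_{L^{1/2}(B_{3/4})}\le CE$.
\end{proof}

\subsection{Regular points}
\begin{lemma}\label{lem:C2}
Near a regular point $z$, $\Gamma$ is $C^2$ and $u$ is $C^3$ up to $\Gamma$. If $\nu$ is the inner normal of $\Omega$ at $z$, then as $t\downarrow0$
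\[
\lambda_1(z+t\nu)=-f(z)\kappa_{\max}t+o(t),\qquad\lambda_{n-1}(z+t\nu)=-f(z)\kappa_{\min}t+o(t).
\]
\end{lemma}

\begin{proof}
Take $z=0$ and $\nu=e_n$. By (F3), $\Gamma$ is a $C^{1,\beta}$ graph $\{x_n=g(x')\}$. The derivatives $u_i$ vanish on $\Gamma$ and have bounded Laplacian in $\Omega$. Hence $u$ is $C^{2,\beta}$ up to $\Gamma$, and $D^2u(0)=f(0)e_n\otimes e_n$. As in \cite{KN77}, set $y=(x',u_n)$ and $v(y)=x_ny_n-u$. Then $v\in C^{2,\beta}$ vanishes on $\{y_n=0\}$ and solves the elliptic equation
\[
\frac{1+|\nabla'v_n|^2}{v_{nn}}-\Delta'v=f(y',v_n)\qquad\text{in }\{y_n>0\}.
\]
Tangential difference quotients of $v$ solve linear equations with uniformly $C^\beta$ coefficients. They are uniformly $C^{1,\beta}$, so the right-hand sides of these equations are uniformly Dini. By (F4), $v_i\in C^2$ for $i<n$, and then $v\in C^3$ by the equation. Thus $g=v_n(\cdot,0)\in C^2$ and $u\in C^3$.

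Differentiating $u_n(x',g(x'))=0$ twice gives $D'^2u_n(0)=-f(0)D^2g(0)$. Hence $D'^2u(te_n)=-tf(0)D^2g(0)+o(t)$, while $u_{in}(te_n)=O(t)$ for $i<n$ and $u_{nn}(te_n)\to f(0)$. The expansions follow.
\end{proof}

\subsection{The thin obstacle problem}
A continuous function $\phi$ solves the thin obstacle problem if it is superharmonic, nonnegative on $\{x_n=0\}$, and harmonic outside $\{x_n=0,\ \phi=0\}$. We use two facts.
\begin{itemize}
\item[(T1)] Let $\phi\not\equiv0$ be a solution in $\R^n$ with $|\phi|\le C(1+|x|)^3$. By Almgren's monotonicity formula, there is $\lambda\le3$ such that $|\phi|\le C(1+|x|)^\lambda$ and, along some $R_j\to\infty$, positive multiples of $\phi(R_j\,\cdot)$ converge locally uniformly to a nonzero $\lambda$-homogeneous solution \cite{PSU12}.
\item[(T2)] Solutions of homogeneity $2$ are harmonic polynomials \cite{GP09}. There are no nonzero solutions of homogeneity in $(2,3)$ \cite[Theorem 1]{FrS24}. Solutions of homogeneity $3$ vanish on $\{x_n=0\}$ \cite[Section 5]{FROS20}.
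\end{itemize}
These facts are usually stated for solutions that are even in $x_n$. The general case follows because the odd part of a solution is harmonic. By reflection, a $3$-homogeneous solution $q$ is the sum of a harmonic cubic polynomial and of $|x_n|$ times a quadratic form. In particular
\begin{equation}\label{eq:q}
|q|\le C|x_n|\ \text{ in }B_1,\qquad\int_{B_1}q\,x_i=0\quad(i=1,\dots,n).
\end{equation}

\subsection{Distance from rank one}
From now until the end of Section \ref{sec:proof}, $u$ is normalized. Fix a smooth, radially nonincreasing function $\eta$ with integral $1$, constant in $B_{1/2}$, and with $\{\eta>0\}=B_1$. Define
\[
A(r):=\int\Big(D^2u_r+\frac{1-\Delta u_r}{n}\,I\Big)\eta\,dx,\qquad m(r):=1-\max_{|\xi|=1}\xi\cdot A(r)\xi .
\]
As $\tr A=1$, we have $m\le1$. If $e_n$ is a top eigenvector of $A(r)$, then
\begin{equation}\label{eq:m}
m(r)=\int\Big(\Delta'u_r+\frac{n-1}{n}f_r\chi_{\Lambda_r}\Big)\eta\,dx+O(r).
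\end{equation}

\begin{lemma}\label{lem:mono}
There are universal $m_0,r_0\in(0,\frac14)$ such that
\[
\min\{m(r),m_0\}\ge\min\{m(s),m_0\}-Cs\qquad\text{for }0<r\le s\le r_0 .
\]
\end{lemma}

\begin{proof}
We first choose $m_0$ and $r_0$ so that, if $r\le r_0$, $m(r)\le m_0$ and $\xi$ is a top eigenvector of $A(r)$, then
\begin{equation}\label{eq:slab}
\Lambda_r\cap B_1\subset\{|x\cdot\xi|\le1/(2\sqrt n)\}.
\end{equation}
This is possible by compactness. Indeed, suppose $r_k\to0$, $\limsup m_k(r_k)\le0$ and $\xi_k=e_n$. By (F1) and \eqref{eq:m}, any limit of $u^k_{r_k}$ is convex and satisfies $\Delta'u=0$ and $\Delta u=1$ in $B_1$. It therefore equals $\frac12x_n^2$ there.

Denote by $(\cdot)^\circ$ the trace-free part. The field $x\eta$ is the gradient of a compactly supported function $Z$. Differentiating under the integral and integrating by parts, we get
\[
rA'(r)=-\int(D^2u_r)^\circ\Delta Z=-\int\Delta u_r\,(D^2Z)^\circ=\int\Delta u_r\,k(x)\Big(\frac{x\otimes x}{|x|^2}-\frac In\Big),
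\]
where $k:=-x\cdot\nabla\eta\ge0$ is radial and vanishes in $B_{1/2}$. Now $\Delta u_r=1+O(r)-f_r\chi_{\Lambda_r}$, and the constant contributes nothing. So \eqref{eq:slab} gives
\[
r\,\xi\cdot A'(r)\xi\ge-Cr+\int_{\Lambda_r}f_r\,k\,\Big(\frac1n-\frac{(x\cdot\xi)^2}{|x|^2}\Big)\ge-Cr .
\]
Thus the locally Lipschitz function $m$ satisfies $m'\le C$ a.e.\ on $\{m\le m_0\}$.
\end{proof}

\begin{lemma}\label{lem:lip}
For every $r\le r_0$ there is a unit vector $\xi$ such that
\[
\|u_r-\tfrac12(x\cdot\xi)^2\|_{C^1(B_{1/4})}\le C\big(m(r)_++M(r)\big).
\]
\end{lemma}

\begin{proof}
We may assume that $N:=m(r)_++M(r)$ is small. Let $e_n$ be a top eigenvector of $A(r)$. Since $D^2u_r\ge-N$, \eqref{eq:m} bounds $\chi_{\Lambda_r}$ and $D'^2u_r$ in $L^1(B_{1/2})$ by $CN$. By the equation, the same holds for $\Delta u_r-1$ and $\de_{nn}u_r-1$.

In $B_{1/2}$ write $u_r-\frac12x_n^2=h+g$, where $g$ is the Newtonian potential of $(\Delta u_r-1)\chi_{B_{1/2}}$ and $h$ is harmonic. Then $\|g\|_{L^1(B_{1/2})}\le CN$. The function $h$ coincides with its radial mollifications, so $D'^2h$, $h_{nn}$ and their derivatives are $O(N)$ in $B_{2/5}$. Every third derivative of $h$ is among these. Hence, for some $b\in\R^{n-1}$ and some affine $\ell$,
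\[
\|u_r-\tfrac12x_n^2-x_n\,b\cdot x'-\ell\|_{L^1(B_{2/5})}\le CN .
\]
Testing $D^2u_r\ge-N$ with a bump function gives $e_n\otimes e_n+e_n\otimes b+b\otimes e_n\ge-CN$. Evaluating on $(b/|b|,-|b|)$ yields $|b|^2\le CN$. So, with $\xi:=(b,1)/|(b,1)|$, the function $\psi:=u_r-\frac12(x\cdot\xi)^2-\ell$ satisfies $\|\psi\|_{L^1(B_{2/5})}\le CN$.

Rotate so that $\xi=e_n$. Then $D'^2\psi\ge-N$ and $\psi_{nn}\le CN$, so $\tilde\psi:=\psi+CN(|x'|^2-x_n^2)$ is convex in $x'$ and concave in $x_n$. It lies below its averages over small horizontal discs, which are concave in $x_n$. It lies above its averages over small vertical segments, which are convex in $x'$. Convex functions are locally controlled by their $L^1$ norm, so $|\tilde\psi|\le CN$ in $B_{1/3}$. Separate convexity then gives $\|\psi\|_{C^1(B_{1/4})}\le CN$. Finally, $u_r$ and $\nabla u_r$ vanish at $0$, so the coefficients of $\ell$ are $O(N)$.
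\end{proof}

\section{Linear Decay at Large Scales}\label{sec:large}

\begin{proposition}\label{prop:large}
For every $\delta\in(0,1)$ there is $K$, depending on $\delta$ and on the universal data, such that the following holds. If $0<\rho\le r_0$ and $\delta\,m(r)\le M(r)$ for all $r\in[\rho,r_0]$, then $M(\rho)\le K\rho$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $\delta$. Suppose that there are normalized solutions $u^k$ and radii $\rho_k$ that satisfy the hypothesis, with $K_k:=M_k(\rho_k)/\rho_k\to\infty$. Replacing $\rho_k$ by a maximum point of $M_k(r)/r$ on $[\rho_k,r_0]$, we may assume $M_k(r)\le K_kr$ on this interval. By (F2), $\rho_k\to0$ and $\eps_k:=M_k(\rho_k)=K_k\rho_k\to0$.

\medskip\noindent\textbf{Step 1: linearization.} Let $r_1:=r_0/4$. For $r\in[\rho_k,r_1]$, Lemma \ref{lem:lip} at scale $4r$ gives $\xi_k(r)$ with
\[
\|u^k_r-\tfrac12(x\cdot\xi_k(r))^2\|_{C^1(B_1)}\le CM_k(4r).
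\]
Rotate so that $\xi_k(\rho_k)=e_n$. Comparing consecutive dyadic scales, we find
\begin{equation}\label{eq:Ek}
E_k(r):=\|u^k_r-\tfrac12x_n^2\|_{C^1(B_1)}\le C\sum_{j\ge0}\min\{2^{-j}K_kr,\ \omega_0(4r)\}.
\end{equation}
Set $E_k:=0$ outside $[\rho_k,r_1]$. Then $E_k(t/K_k)\le C\min\{t,1\}$, and $E_k(t/K_k)\to0$ for each fixed $t$. By dominated convergence,
\begin{equation}\label{eq:oK}
\int_{\rho_k}^{r_1}\frac{E_k(r)^2}{r^2}\,dr=K_k\int_0^\infty\frac{E_k(t/K_k)^2}{t^2}\,dt=o(K_k).
\end{equation}
Since $\nabla u^k=0$ on the contact set, we also have, for $r\in[\rho_k,r_1]$,
\begin{equation}\label{eq:width}
\Lambda^k_r\cap B_1\subset\{|x_n|\le E_k(r)\}.
\end{equation}

By \eqref{eq:Ek}, a subsequence of $\phi_k:=(u^k_{\rho_k}-\frac12x_n^2)/\eps_k$ converges locally uniformly to a function $\phi$ with $|\phi|\le C(1+|x|)^3$. On each fixed ball, $\Delta\phi_k\le C/K_k$, and $|\Delta\phi_k|\le C/K_k$ outside the contact set. On the contact set, $|x_n|$ and $|\phi_k|$ are $O(\eps_k)$ by \eqref{eq:width}. Moreover $\phi_k\ge0$ on $\{x_n=0\}$. Hence $\phi$ solves the thin obstacle problem in $\R^n$.

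\medskip\noindent\textbf{Step 2: testing against cubic solutions.} Let $q$ be a $3$-homogeneous solution of the thin obstacle problem. Put $w_r:=u^k_r-\frac12x_n^2$ and $I(r):=r^{-1}\int_{\de B_1}w_r\,q$. The measure $\Delta q$ is nonpositive and lives on $\{x_n=0\}$, where $w_r\ge0$. So Green's identity gives
\[
I'(r)=\frac1{r^2}\int_{B_1}(q\,\Delta w_r-w_r\,\Delta q)\ge\frac1{r^2}\int_{B_1}q\,\big(f^k_r-1-f^k_r\chi_{\Lambda^k_r}\big).
\]
We have $|f^k_r-1-r\nabla f^k(0)\cdot x|\le r\omega(r)$ in $B_1$. Therefore \eqref{eq:q} and \eqref{eq:width} yield
\[
I'(r)\ge-C\frac{\omega(r)}r-C\frac{E_k(r)^2}{r^2}.
\]
Fix $R\ge1$ and integrate from $R\rho_k$ to $r_1$. By \eqref{eq:dini} and \eqref{eq:oK},
\[
K_kR^{-3}\int_{\de B_1}\phi_k(R\,\cdot)\,q=I(R\rho_k)\le o(K_k).
\]
We conclude that
\begin{equation}\label{eq:polar}
\int_{\de B_1}\phi(R\,\cdot)\,q\le0\qquad\text{for all }R\ge1\text{ and all such }q.
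\end{equation}

\medskip\noindent\textbf{Step 3: conclusion.} If $\phi\not\equiv0$, let $\lambda$ be as in (T1). Then $\lambda\ne3$, since otherwise we could take for $q$ the blow-down of $\phi$ and contradict \eqref{eq:polar}. So $\lambda\le2$ by (T2). In all cases, along some $R_j\to\infty$ the functions $R_j^{-2}\phi(R_j\,\cdot)$ converge uniformly in $B_1$ to a harmonic quadratic form $Q$, possibly zero, with $Q\ge0$ on $\{x_n=0\}$.

The Hessian of $\frac12x_n^2+\eps_kQ$ has trace $1$, and its eigenvalues are at least $-O(\eps_k^2)$. So this polynomial is within $O(\eps_k^2)$ of some $p_k\in\mathcal P_2$. For fixed $R\ge2$, Lemma \ref{lem:sub} gives
\[
\eps_k\le M_k(R\rho_k/2)\le C\big(\|u^k_{R\rho_k}-p_k\|_{L^\infty(B_1)}+R\rho_k\big).
\]
Dividing by $\eps_k$ and letting $k\to\infty$, we obtain $1\le C\|R^{-2}\phi(R\,\cdot)-Q\|_{L^\infty(B_1)}$. This is false for $R=R_j$ and $j$ large.
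\end{proof}

\section{Improvement of Convexity at Small Scales}\label{sec:small}

\begin{proposition}\label{prop:small}
There are universal $\delta_1,C_1,C_2>0$ such that the following holds. If $\delta\le\delta_1$, $0<\rho\le r_0$ and $M(\rho)\le\delta\,m(\rho)$, then $M(r)\le C_1\delta\,m(r)$ for all $r\le\rho$. Moreover, for every $\eps\in(0,1]$,
\[
M(r)\le\eps\,m(r)\qquad\text{whenever }r\le e^{-C_2L(\eps)}\rho .
\]
\end{proposition}

The proof rests on a one-step estimate. Let $G\ge0$ be the Green function of $B_1$, and set
\[
U_r(x):=\int_{\Lambda_r\cap B_1}G(x,y)f_r(y)\,dy,\qquad\sigma(r):=\max U_r,\qquad\gamma(r):=1-\frac{M(r/2)}{M(r)}.
\]
By the maximum principle $U_{r/2}\le4U_r(\cdot/2)$, so $\sigma(r/2)\le4\sigma(r)$.

\begin{lemma}\label{lem:step}
There is a dimensional $\gamma_0>0$ with the following property. Let $r\le r_0$, and suppose that $\|u_r-\frac12(x\cdot\xi)^2\|_{L^\infty(B_1)}\le N$ for some unit vector $\xi$ and some $N\ge M(r)$. Then:
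\begin{enumerate}
\item[(i)] $\sigma(r)\le CN$;
\item[(ii)] if $\gamma(r)\le\gamma_0$, then $\sigma(r)\ge M(r)/10$;
\item[(iii)] if $\sigma(r/2)\ge\sigma(r)/2$, then $\gamma(r)\ge c/\Theta(M(r)/N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $u,\Lambda,U,\sigma,\gamma,M$ for $u_r,\Lambda_r,U_r,\sigma(r),\gamma(r),M(r)$. Let $\Phi$ be the corrector from the proof of Lemma \ref{lem:sub}, so that $\|\Phi\|_{C^2}\le Cr$, and decompose
\[
u=h+U+\Phi,\qquad\Delta h=1\ \text{ in }B_1,\qquad h=u\ \text{ on }\de B_1 .
\]
The harmonic function $h-\frac12(x\cdot\xi)^2$ is bounded by $N$. This proves (i) and shows that
\begin{equation}\label{eq:hyy}
|D^2h-\xi\otimes\xi|\le CN\qquad\text{in }B_{3/4}.
\end{equation}
As $\Theta$ is bounded below, we may assume $\gamma\le\gamma_0$ in (iii) as well. The definition of $M$ gives $r\le2\gamma M$.

\medskip\noindent\textbf{Step 1: the contact set is small.} Choose $x_1\in\overline{B_{1/2}}$ and a unit vector $e$ with $-u_{ee}(x_1)=M(r/2)-r/2$. The function $v$ of Lemma \ref{lem:sub} satisfies $v\le M$ and $v(x_1)\ge(1-C\gamma)M$. In $\{u>0\}$ the function $\sigma v+MU$ is subharmonic, and it is at most $\sigma M$ on the boundary of this set. Hence $U(x_1)\le C\gamma\sigma$. Since $G(x_1,y)\ge c(1-|y|)$, we obtain
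\begin{equation}\label{eq:V}
V:=\int_{\Lambda\cap B_1}(1-|y|)\,dy\le C\gamma\sigma .
\end{equation}
Note that $\|U\|_{L^1(B_1)}+\|\Delta U\|_{L^1(B_{3/4})}\le CV$. Consequently $D^2U$ is bounded by $CV$ in weak $L^1(B_{1/2})$.

\medskip\noindent\textbf{Step 2: $h$ is almost concave along $e$.} The harmonic function $h_{ee}$ coincides with its radial mollifications. As $u_{ee}\ge-M$, this gives
\[
h_{ee}\ge-M-CV-Cr\ge-M-C\gamma(M+\sigma)\qquad\text{in }B_{7/8}.
\]
The function $M-v$ is nonnegative and superharmonic, so $\int_{B_{1/2}}(M-v)\le C\gamma M$ by the weak Harnack inequality. Hence there is $x_2\in B_{1/2}$ with $v(x_2)\ge(1-C\gamma)M>0$ and $|D^2U(x_2)|\le CV$. At this point $h_{ee}\le-M+C\gamma(M+\sigma)$. Harnack's inequality then gives
\begin{equation}\label{eq:hee}
h_{ee}\le-M+C\gamma(M+\sigma)\qquad\text{in }B_{3/4}.
\end{equation}
From $u\ge0$ and $u(0)=0$ we get $h\ge-\sigma-Cr$ and $h(0)\le Cr$. Therefore
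\[
-2\sigma-Cr\le h(e/2)+h(-e/2)-2h(0)\le-\tfrac14M+C\gamma(M+\sigma),
\]
which proves (ii) if $\gamma_0$ is small. In particular $r\le C\gamma\sigma$, and $h_{ee}\le C\gamma\sigma$ in $B_{3/4}$.

\medskip\noindent\textbf{Step 3: the ribbon.} Assume $\sigma(r/2)\ge\sigma/2$. The maximum of $U_{r/2}$ is attained on $\Lambda_{r/2}$, so there is $z\in\Lambda\cap\overline{B_{1/2}}$ with $U(z)\ge\sigma/8$. Thus $h(z)\le-\sigma/8+Cr$. Changing the sign of $e$ if necessary, we have $h_e(z)\le0$, and so
\[
h(z+te)\le-\sigma/8+C\gamma\sigma\qquad\text{for }0\le t\le1/8 .
\]
Let $Y$ be an $(n-2)$-dimensional subspace orthogonal to $\xi$ and $e$. Put $s:=c_0(M/N)^{1/2}$ with $c_0$ small, and
\[
T:=\{z+te+y:\ 0\le t\le1/8,\ y\in Y,\ |y|\le s\}\subset B_{3/4}.
\]
Denote by $\langle\cdot\rangle_T$ the average over $T$. In this average the terms linear in $y$ cancel, so \eqref{eq:hyy} gives $\langle h\rangle_T\le-\sigma/8+C\gamma\sigma+CNs^2$. Since $U\ge-h-Cr$ and $M\le10\sigma$, we get $\langle U\rangle_T\ge\sigma/16$ for $c_0$ and $\gamma_0$ small.

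On the other hand, $G(x,y)\le C(1-|y|)|x-y|^{2-n}$ for $x\in B_{3/4}$. The integral of $|x-y|^{2-n}$ over a segment parallel to $e$, whose line is at distance $\varrho\le2$ from $y$, is at most $C\varrho^{3-n}$ if $n\ge4$, and $C\log(4/\varrho)$ if $n=3$. Averaging over the $(n-2)$-dimensional disc of radius $s$ gives $\langle|\cdot-y|^{2-n}\rangle_T\le C\Theta(M/N)$ for all $y\in B_1$. Hence, by \eqref{eq:V},
\[
\sigma/16\le\langle U\rangle_T\le C\,\Theta(M/N)\,V\le C\,\Theta(M/N)\,\gamma\sigma .
\]
This proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Since $\rho\le M(\rho)\le\delta m(\rho)$ and $m\le1$, Lemma \ref{lem:mono} gives $m(r)\ge m_0m(\rho)-C\rho\ge\frac12m_0m(\rho)$ for $r\le\rho$. As $M$ is increasing, the first assertion follows with $C_1=2/m_0$. Repeating the argument with any $s\le\rho$ in place of $\rho$, we find, for $\delta_1$ small,
\[
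m^*(r):=\max_{[r,\rho]}m\le C_1m(r),\qquad\eps(r):=\frac{M(r)}{m^*(r)}\le1\qquad(r\le\rho).
\]
Both $M(r)$ and $\eps(r)$ decrease as $r$ decreases. By Lemma \ref{lem:lip} at scale $4r$, Lemma \ref{lem:step} applies with $N=Cm^*(r)$ at every $r\le\rho/4$.

We claim that $\eps(\cdot)$ is halved within $C\Theta(\eps(r))$ dyadic steps from any $r\le\rho/4$. Write $\bar\eps:=\eps(r)$, and let $\gamma_j,\sigma_j$ be the values of $\gamma,\sigma$ at $2^{-j}r$. Suppose that $\eps(2^{-J}r)>\bar\eps/2$. Then $M(2^{-J}r)>M(r)/2$, so $\sum_{j<J}\gamma_j<1$. By (iii), at most $C\Theta(\bar\eps)$ indices $j<J$ satisfy $\sigma_{j+1}\ge\sigma_j/2$. As $\sigma_{j+1}\le4\sigma_j$ for all $j$, (i) gives
\[
\sigma_j\le2^{-j}\,8^{C\Theta(\bar\eps)}\,Cm^*(r)\qquad\text{for }j\le J.
\]
Unless $J\le C$, there is $j\in[J-C,J)$ with $\gamma_j\le\gamma_0$. For this index, (ii) gives $\sigma_j\ge M(r)/20=\bar\eps\,m^*(r)/20$. Hence $J\le C\Theta(\bar\eps)+C\log(2/\bar\eps)\le C\Theta(\bar\eps)$, as claimed.

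Starting from $\rho/4$, the number of dyadic steps needed to bring $\eps(\cdot)$ below $\eps/C_1$ is therefore at most
\[
C\sum_{i\ge0,\ 2^i\eps\le C_1}\Theta(2^i\eps/C_1)\le CL(\eps).
\]
From that scale on, $M\le\eps\,m^*/C_1\le\eps\,m$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

\subsection{Flat scales}
We say that a scale $r$ is \emph{flat} if, after a rotation, $\{u_r>0\}\cap B_1$ is the disjoint union of the sets $\{x_n>g_+(x')\}\cap B_1$ and $\{x_n<g_-(x')\}\cap B_1$, where $\|\nabla g_\pm\|_{C^{0,\beta}}\le1/100$. One of the two sets may be empty.

\begin{lemma}\label{lem:alt}
There is a universal $\delta_0>0$ such that the following holds. If $r\le r_0$, $M(r)\le\delta_0m(r)$ and $r/16$ is not flat, then $\lambda_{n-1}(y)\ge\delta_0m(r)$ for all $y\in\Omega\cap B_{r/8}$ with $d(y)\ge r/128$.
\end{lemma}

\begin{proof}
Suppose that the statement fails with $\delta_0=1/k$ for some $u^k$ and $r_k$. Write $u_k:=u^k_{r_k}$ and $m_k:=m_k(r_k)$, and note that $r_k\le M_k(r_k)=o(m_k)$. There are points $y_k\to y\in\overline{B_{1/8}}$ such that $u_k>0$ in $B_{1/128}(y_k)$ and the $(n-1)$-th eigenvalue of $D^2u_k(y_k)$ is $o(m_k)$. We show that $r_k/16$ is flat along a subsequence, which is a contradiction.

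\medskip\noindent\textbf{Case 1: $m_k\to m_\infty>0$.} The $u_k$ converge to a convex global solution $u_\infty$, and the convergence is $C^2$ near $y$. After a rotation, $D'^2u_\infty(y)=0$. Near $y$ the function $\Delta'u_\infty$ is nonnegative and harmonic, so it vanishes. By convexity and analyticity, $D^2u_\infty=e_n\otimes e_n$ in a component of $\{u_\infty>0\}$. As $u_\infty$ and $\nabla u_\infty$ vanish on its boundary, this component is a half-space. A convex function that vanishes on a horizontal hyperplane depends only on $x_n$. Thus
\[
u_\infty=\tfrac12(x_n-b)_+^2+\tfrac12(a-x_n)_+^2,\qquad-\infty\le a\le b\le+\infty,
\]
and $a<b$ because $m_\infty>0$. By nondegeneracy, for large $k$, $u_k$ vanishes in $B_2$ on a fixed hyperplane $\{x_n=t\}$ with $a<t<b$. Its restrictions to the two sides, extended by zero, are solutions, and (F3) applies to each of them.

\medskip\noindent\textbf{Case 2: $m_k\to0$.} By Lemma \ref{lem:lip}, after a rotation $\phi_k:=(u_k-\frac12x_n^2)/m_k$ converges uniformly in $B_{1/4}$ to some $\phi$, and the contact sets lie in $\{|x_n|\le Cm_k\}$. The limit is convex in $x'$, concave in $x_n$, and harmonic outside $\{x_n=0\}$. It is nonnegative on $\{x_n=0\}$, and $\phi(0)=0$.

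Near $y$, $\phi$ is harmonic and the convergence is $C^2$. The lowest $n-1$ eigenvalues of $D^2u_k(y_k)$, divided by $m_k$, converge to those of $D'^2\phi(y)$. So $D'^2\phi(y)=0$. As in Case 1, it follows that $D'^2\phi=0$ and $\phi_{nn}=0$ in one of the two half-balls, say the upper one. There $\phi=\ell_0(x')+x_n\ell(x')$ with $\ell_0,\ell$ affine. Since $\ell_0\ge0=\ell_0(0)$, we have $\ell_0=0$. The function $\psi:=\phi-x_n\ell(x')$ vanishes for $x_n\ge0$, so $\psi\le0$ by concavity.

If $\psi\equiv0$, then $A_k(r_k/8)=e_n\otimes e_n+m_k(D^2\phi+o(1))$ with $\phi_{nn}=0$. This gives $m_k(r_k/8)=o(m_k)$, against Lemma \ref{lem:mono}. So, by Hopf's lemma, $\psi\le-2a(x_n)_-$ in $B_{1/5}$ for some $a>0$. Equivalently, $\phi\le x_n(\ell+a)-a|x_n|$. Let $t=t_k(x)$ be the signed distance to the hyperplane $\Pi_k:=\{x_n+m_k(\ell(x')+a)=0\}$. Then
\[
u_k\le\tfrac12t^2-am_k|t|+o(m_k)\qquad\text{in }B_{1/5}.
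\]
Fix $s:=\min\{a/(n+1),1/30\}$. For $z\in\Pi_k\cap B_{1/6}$ consider
\[
W:=\tfrac12t^2+m_k\big(|x-z|^2-(n+1)t^2\big).
\]
For large $k$ we have $W\ge0$ and $\Delta W=1-2m_k\le f^k_{r_k}$. On $\de B_s(z)$ we have $W-u_k\ge m_k(s^2-o(1))>0$. By comparison, $u_k(z)\le W(z)=0$. Thus $u_k$ vanishes on $\Pi_k\cap B_{1/6}$. The functions $u_k\chi_{\{\pm t>0\}}$ are therefore solutions in $B_{1/6}$. They converge to $\frac12(x_n)_\pm^2$, and (F3) applies.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $S\le r_0$ be flat, and let $x\in\Omega$ satisfy $|x|=d(x)\le S/4$. Then there is $y\in\Omega$ with $|y|=S/2$ and $d(y)\ge S/4$ such that
\begin{equation}\label{eq:flat}
\lambda_1(x)\ge-CM(S)\frac{|x|}S,\qquad\lambda_{n-1}(x)\ge\big(c\,\lambda_{n-1}(y)-CM(S)\big)\frac{|x|}S .
\end{equation}
\end{lemma}

\begin{proof}
We work with $u_S$, rescale $x$ accordingly, and write $M=M(S)$. We may assume that the ball $B_{|x|}(x)$ lies in $D:=\{x_n>g_+\}\cap B_1$. Then $g_+(0)=0$, and we take $y=e_n/2$. Choose a domain $D'$, with universal $C^{1,\beta}$ bounds, such that $D\cap B_{3/4}\subset D'\subset D$. Let $h$ be harmonic in $D'$, with continuous boundary values in $[0,1]$ that equal $0$ in $B_{1/2}$ and $1$ outside $B_{3/4}$.

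Let $P$ be an orthogonal projection and $w:=\tr(PD^2u_S)$. Then $\Delta w=\divergence(P\nabla f_S)$ in $D'$ and $w\ge-CM$. By (F2), $\liminf w\ge0$ at the graph of $g_+$. Let $\Psi\in H^1_0(D')$ solve the same equation as $w$. By (F4), $\|\Psi\|_{C^1}\le CS\le CM$ and $h(x)\le C|x|$. The harmonic function $w-\Psi+CMh$ is nonnegative by the maximum principle, so (F4) gives
\[
w(x)\ge\big(c\,w(y)-CM\big)|x| .
\]
Projections of rank one give the first estimate. For the second, let $P$ project onto the first $n-1$ eigenvectors of $D^2u_S(x)$. Then $w(x)\le(n-1)\lambda_{n-1}(x)$, while $w(y)\ge(\lambda_1+\dots+\lambda_{n-1})(y)\ge\lambda_{n-1}(y)-CM$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:hess} and \ref{thm:curv}}
When $d(x)$ is bounded below, \eqref{eq:hess} follows from the $C^{1,1}$ estimate. Otherwise we normalize $u$ at a point of $\Gamma$ closest to $x$. So it suffices to prove \eqref{eq:hess} for normalized $u$ and for $x\in\Omega$ with $d:=d(x)=|x|\le r_0$. Since $\lambda_1+\eps\lambda_{n-1}\ge-2(\lambda_1)_-$, it is enough to show that
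\begin{equation}\label{eq:goal}
\text{either}\quad\lambda_1(x)\ge-e^{CL(\eps)}d\qquad\text{or}\quad\lambda_1(x)+\eps\lambda_{n-1}(x)\ge0 .
\end{equation}

Fix $\delta:=\min\{\delta_1,\delta_0/C_1\}$. Let $\rho$ be the largest $r\in(0,r_0]$ with $M(r)\le\delta m(r)$, and let $\rho:=0$ if there is none. By Proposition \ref{prop:large} and the continuity of $M$, there is a universal $K$ such that
\[
M(r)\le Kr\qquad\text{for }r\in[\rho,r_0].
\]
(If $\rho=r_0$, this is just the $C^{1,1}$ bound.) If $d\ge\rho/200$, then $\lambda_1(x)\ge-M(\max\{d,\rho\})\ge-200Kd$ and we are done.

Assume $d<\rho/200$. Let $S$ be the first term of the sequence $2d,4d,8d,\dots$ such that either $S\ge\rho/64$ or $2S$ is not flat. Then $S<\rho/32$, and \eqref{eq:flat} holds for some $y\in\Omega$ with $|y|=S/2$ and $d(y)\ge S/4$. Indeed, if $S=2d$ we take $y=x$. Otherwise $S\ge4d$ is flat and Lemma \ref{lem:flat} applies.

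Let $c_1\in(0,1)$ be a small universal constant, and note that $L(c_1\eps)\le CL(\eps)$. If $64S\ge e^{-C_2L(c_1\eps)}\rho$, then \eqref{eq:flat} and $M(S)\le K\rho$ give the first alternative in \eqref{eq:goal}.

If not, then $S<\rho/64$, so $2S$ is not flat. Put $r:=32S$. Proposition \ref{prop:small} gives $M(r)\le\delta_0m(r)$ and $M(S)\le M(r)\le c_1\eps\,m(r)$. By Lemma \ref{lem:alt}, $\lambda_{n-1}(y)\ge\delta_0m(r)$. Hence \eqref{eq:flat} yields
\[
\lambda_1(x)+\eps\lambda_{n-1}(x)\ge(c\,\delta_0-Cc_1)\,\eps\,m(r)\,\frac dS\ge0,
\]
provided $c_1$ is small. This proves Theorem \ref{thm:hess}.

For Theorem \ref{thm:curv}, normalize $u$ at the regular point and apply \eqref{eq:hess} at $t\nu$. Dividing by $t$ and letting $t\downarrow0$, we obtain \eqref{eq:pinch} from Lemma \ref{lem:C2}.\qed

\appendix
\section{Optimality of the rates}\label{app:rate}

We prove Theorem \ref{thm:sharp}(a) and (b). The examples are quantitative versions of the axially symmetric solutions in \cite[Appendix]{FS19}. Write $x=(z,y)\in\R\times\R^{n-1}$ and set
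\[
p:=\frac{|y|^2}{2(n-1)},\qquad q:=z^2-\frac{|y|^2}{n-1}.
\]
We use that $(u-\tilde u)_\pm$ are subharmonic whenever $u,\tilde u$ are solutions with $f\equiv1$. We also use the following \emph{tube estimate}. Let $R\le1$, let $a$ be small, and let $W$ be continuous with $|W|\le Ca$ in $\overline{B_R}$. Suppose that, outside $\{|y|\le C\sqrt a\}$, $W$ is harmonic and vanishes on $\de B_R$. Then
\begin{equation}\label{eq:tube}
\|W\|_{L^1(B_R)}\le C'a/\Theta(a).
\end{equation}
This follows by comparison with a multiple of $a(\sqrt a/|y|)^{n-3}$ if $n\ge4$, and of $a\log(2/|y|)/\log(2/a)$ if $n=3$.

\subsection{A shooting argument}
We choose small dimensional constants $\theta\le\frac14$, $\bar a$ and $a$, in this order. For $|t|\le2a$, let $u=u^t$ be the solution in $B_1$ with $f\equiv1$ and boundary datum $(p-aq+t)_+$. It is even in $z$, radial in $y$, and depends continuously on $t$. Put $w_j:=\theta^{-2j}u(\theta^j\cdot)-p$. Let $c_j-a_jq$ be the orthogonal projection of $w_j$ onto the span of $1$ and $q$ in $L^2(B_1)$, and set $b_j:=\|w_j-c_j+a_jq\|_{L^1(B_1)}$. We consider the condition
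\begin{equation}\label{eq:adm}
0<a_j\le\bar a,\qquad b_j\le Ba_j/\Theta(a_j),
\end{equation}
where $B$ is a large constant, fixed after $\theta$ and before $\bar a$. In particular, we may assume that $B/\Theta(\bar a)$ is as small as we like.

By the maximum principle $|w_0|\le Ca$, so $\Lambda\subset\{|y|\le C\sqrt a\}$. Applying \eqref{eq:tube} to $w_0-t+aq$, we find $|a_0-a|+|c_0-t|+b_0\le Ca/\Theta(a)$. Thus \eqref{eq:adm} holds for $j=0$.

\begin{lemma}\label{lem:ind}
If \eqref{eq:adm} holds for $j$ and $|c_j|\le a_j$, then \eqref{eq:adm} holds for $j+1$, and
\begin{equation}\label{eq:rec}
|a_{j+1}-a_j|+|c_{j+1}-\theta^{-2}c_j|\le Ca_j/\Theta(a_j).
\end{equation}
\end{lemma}

\begin{proof}
Write $e_j:=a_j/\Theta(a_j)$. Since $|w_j|$ is subharmonic, $|w_j|\le Ca_j$ in $\overline{B_{1/2}}$. So, in this ball, the rescaled contact set lies in $\{|y|\le C\sqrt{a_j}\}$. Let $h$ be the harmonic replacement of $w_j$ in $B_{1/2}$. By \eqref{eq:tube}, $\|w_j-h\|_{L^1(B_{1/2})}\le Ce_j$. Hence the harmonic function $g:=h-c_j+a_jq$ has $L^1$ norm at most $b_j+Ce_j$. By symmetry, its Taylor polynomial of order three at $0$ is a combination of $1$ and $q$. From
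\[
w_{j+1}=\theta^{-2}c_j-a_jq+\theta^{-2}g(\theta\,\cdot)+\theta^{-2}(w_j-h)(\theta\,\cdot)
\]
we obtain \eqref{eq:rec} and $b_{j+1}\le C\theta^2b_j+C_\theta e_j$, where the last two constants do not depend on $B$. Fix $\theta$ with $C\theta^2\le\frac14$, and take $B\ge4C_\theta$. Then $b_{j+1}\le\frac12Be_j$. For $\bar a$ small, \eqref{eq:rec} shows that $a_{j+1}/a_j$ is close to $1$, so $b_{j+1}\le Be_{j+1}$.

It remains to check that $a_{j+1}\le\bar a$. By Lemma \ref{lem:sub}, $u_{zz}\ge-Ca$ in $B_{1/2}$. Testing $\de_{zz}w_{j+1}$ with a bump function gives $-2a_{j+1}+Cb_{j+1}\ge-Ca$. Hence $a_{j+1}\le Ca\le\bar a$.
\end{proof}

By \eqref{eq:rec}, $|c_{j+1}/a_{j+1}-\theta^{-2}c_j/a_j|\le1$. The intermediate value theorem then gives nested compact intervals $I_0\supset I_1\supset\cdots$ of parameters such that, on $I_j$, \eqref{eq:adm} holds and $c_j/a_j$ has range exactly $[-1,1]$. Since $|L'(s)|\le C\Theta(s)/s$, \eqref{eq:rec} also gives
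\begin{equation}\label{eq:slow}
L(a_j)\le C(j+1)\qquad\text{for }t\in I_j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sharp}{\rm(b)}]
Take $t\in\bigcap_jI_j$. The numbers $w_j(0)=\theta^{-2j}u(0)$ are bounded, so $u(0)=0$. Let $\bar x:=(0,\bar y)$ with $|\bar y|=\frac14$. In $B_{1/8}(\bar x)$ the function $w_j-c_j+a_jq$ is harmonic, with $L^1$ norm at most $b_j$. So at $x_j:=\theta^j\bar x$ we have $u_{zz}\le-2a_j+Cb_j\le-a_j$ and $\theta^j/8\le d(x_j)\le\theta^j/4$. The conclusion follows from \eqref{eq:slow}.
\end{proof}

\subsection{A neck}
For $\ell>0$ let $\Psi_\ell(y)$ be the solution that vanishes for $|y|\le\ell$ and is given, for $|y|\ge\ell$, by
\[
p-\frac{\ell^2}{2(n-3)}+\frac{\ell^{n-1}|y|^{3-n}}{(n-1)(n-3)}\quad(n\ge4),\qquad p-\frac{\ell^2}4-\frac{\ell^2}2\log\frac{|y|}\ell\quad(n=3).
\]
Put $\alpha(\ell):=\ell^2/(2(n-3))$ if $n\ge4$, and $\alpha(\ell):=\frac12\ell^2\log(1/\ell)$ if $n=3$. As $\ell\to0$, we have $(\Psi_{k\ell}-p)/\alpha(\ell)\to-k^2$ in $L^1(B_1)$, uniformly for $k\in[\frac12,2]$.

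\begin{lemma}\label{lem:neck}
Let $\ell$ be small and $a:=\alpha(\ell)$. Suppose that $u$ is a solution in $B_1$ with $f\equiv1$ and $\|u-p+a(1+q)\|_{L^1(B_1)}\le Ba/\Theta(a)$. Then there is a regular point in $\Gamma\cap B_{1/2}$ at which $\kappa_{\max}\ge\ell/3$ and $\kappa_{\min}\ge-2/\ell$.
\end{lemma}

\begin{proof}
Let $\varphi(z):=\sqrt{1+z^2}$ and $\vartheta:=10^{-3}$. We claim that, for $|z_0|\le\frac14$,
\begin{equation}\label{eq:neck}
\begin{aligned}
u(z_0,y)&=0&&\text{if }|y|\le(\varphi(z_0)-\vartheta)\ell,\\
u(z_0,y)&>0&&\text{if }(\varphi(z_0)+\vartheta)\ell<|y|\le2\ell .
\end{aligned}
\end{equation}
Let $k:=\varphi(z_0)\mp\vartheta$, $\Psi:=\Psi_{k\ell}$ and $D:=(u-\Psi)/a$. As $\ell\to0$, $D\to k^2-1-q$ in $L^1(B_1)$, uniformly in $z_0$. As in Lemma \ref{lem:ind}, $\Lambda\cap B_{1/2}\subset\{|y|\le C\sqrt a\}$, so in $B_{1/2}$ the convergence is locally uniform away from the axis. For a small fixed $s$ with $s^2\le\vartheta/4$, the limit has sign $\mp$ and absolute value at least $\vartheta$ in $B_{2s}((z_0,0))$. Therefore the subharmonic function $D_\pm$ tends to $0$ uniformly on the closure of $B':=B_s((z_0,0))$.

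Let $Z:=(z-z_0)^2-2\Psi$. For small $\ell$, on $\de B'$ we have $Z\ge-s^2$ everywhere, and $Z\ge s^2/2$ where $|y|\le s/2$. Hence $\pm D\le Z$ on $\de B'$. With the upper sign, this reads
\[
u\le(1-2a)\Psi+a(z-z_0)^2 ,
\]
and the right-hand side is nonnegative with Laplacian at most $1$. With the lower sign, it reads
\[
u\ge(1+2a)\Psi-a(z-z_0)^2,
\]
and the right-hand side has Laplacian $1$ wherever it is positive. By comparison, these inequalities hold in $B'$. Setting $z=z_0$ gives \eqref{eq:neck}.

Now let $K_t:=\{|z|\le\frac14,\ |y|\le\ell(t+z^2/4)\}$. On $[-\frac14,\frac14]$ the function $\varphi(z)-z^2/4$ has minimum $1$, attained at $0$, and it exceeds $1.01$ at the endpoints. By \eqref{eq:neck}, the largest $t$ with $K_t\subset\Lambda$ satisfies $|t-1|\le\vartheta$, and $\Gamma$ touches the surface $\{|y|=\ell(t+z^2/4)\}$ at a point with $|z|<\frac14$. This surface has one principal curvature that is at least $\ell/3$, and the others are at least $-2/\ell$. We conclude as in Remark \ref{rmk:visc}.
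\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}{\rm(a)}]
Let $j:=\lfloor c_1L(\eps)\rfloor$ with $c_1$ small, and choose $t\in I_j$ with $c_j=-a_j$. If $\bar a$ is small enough, Lemma \ref{lem:neck} applies to $\theta^{-2j}u(\theta^j\cdot)$, with $\alpha(\ell)=a_j$. By \eqref{eq:slow}, for small $\eps$ we have $a_j\ge6\eps$ if $n\ge4$, and $a_j\ge\sqrt\eps$ if $n=3$. In both cases $\ell^2\ge12\eps$. Scaling back, we find a regular point at which
\[
\kappa_{\max}+\eps\kappa_{\min}\ge\theta^{-j}\Big(\frac\ell3-\frac{2\eps}\ell\Big)\ge\frac12\,\theta^{-j}\sqrt\eps\ge e^{cL(\eps)} .
\]
In the last step we used that $\log(1/\eps)=o(L(\eps))$.
\end{proof}

\section{Necessity of the Dini condition}\label{app:dini}

We prove Theorem \ref{thm:sharp}(c). It suffices to treat $n=2$ and then add dummy variables. Take $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$. For a small $c_0>0$ define
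\[
S_N(x):=\sum_{j=1}^N\omega(2^{-j})\zeta(2^jx),\qquad\psi:=c_0S_N\cdot\big(x_1^2-\tfrac13x_2^2\big),\qquad u:=\tfrac12(x_2-\psi)_+^2 .
\]
Then $\Delta u=f_N\chi_{\{u>0\}}$, with the smooth right-hand side
\[
f_N:=1-\Delta(x_2\psi)+\tfrac12\Delta(\psi^2).
\]

Write $t=|x|\le1$. The constants below do not depend on $N$. For $1\le k\le4$ we have $|D^kS_N|\le C\omega(t)t^{-k}$. By concavity, $\omega(s)\le C(s\,\omega(t)/t)^{1/2}$ for $t/2\le s\le1$, and hence $S_N\le C(\omega(t)/t)^{1/2}$. Since $x_2(x_1^2-\frac13x_2^2)$ is harmonic, it follows that
\[
|D^k(f_N-1)|\le Cc_0\,\omega(t)\,t^{1-k}\qquad(k=0,1,2).
\]
Let $h:=|x-\tilde x|$. We use the bound with $k=1$ when $\max\{|x|,|\tilde x|\}\le2h$, and the bound with $k=2$ otherwise. This gives $|\nabla f_N(x)-\nabla f_N(\tilde x)|\le Cc_0\,\omega(h)$. So $f_N$ has the required properties when $c_0$ is small.

Near the origin $S_N$ is constant, and $\Gamma$ is the smooth curve $\{x_2=\psi\}$. Its curvature at $0$ is $2c_0\sum_{j\le N}\omega(2^{-j})$, which tends to $+\infty$ as $N\to\infty$.\qed

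\end{document}
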